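\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ot}{\widetilde\Omega}
\newcommand{\jz}{\langle\zeta\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Partial data for isotropic elasticity]{Partial data inverse problem for linear and nonlinear isotropic elasticity in dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that both Lam\'e parameters of a smooth isotropic elastic body in the plane are determined by displacements and tractions on an arbitrary open piece of the boundary. Neither parameter is assumed to be constant or nearly constant. For a nonlinear isotropic material, the same measurements determine the whole Taylor series of the stored energy, provided it is known to infinite order on that piece. The proof uses higher-order linearization and CGO solutions. A maximum principle in the joint variables of position and frequency turns the partial data identities into pointwise ones. We then recover the coefficients by combining nonstationary phases whose sum degenerates.
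\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega\subset\R^2$ is a bounded domain with smooth boundary, and $\Gamma\subset\p\Omega$ is open and nonempty. The displacement $u:\Omega\to\R^2$ of a hyperelastic body in equilibrium solves
\begin{equation}\label{nonlin}
\begin{cases}
\dv\big(D_FW(x,I+\nabla u)\big)=0&\text{in }\Omega,\\
u=f&\text{on }\p\Omega .
\end{cases}
\end{equation}
The stored energy $W(x,F)$ is smooth for $x\in\overline\Omega$ and $F$ in a ball of matrices centred at $I$. We make two assumptions.
\begin{itemize}
\item[(i)] $W(x,O_1FO_2)=W(x,F)$ for rotations $O_1,O_2$, whenever both sides are defined.
\item[(ii)] $W(x,I+H)=\frac12\lambda(x)(\operatorname{tr}H)^2+\frac14\mu(x)|H+H^T|^2+O(|H|^3)$, where $\mu>0$ and $\lambda+\mu>0$ on $\overline\Omega$.
\end{itemize}
The linearization of \eqref{nonlin} at $u=0$ is the Lam\'e system
\[
Lu:=\dv\big(\lambda(\dv u)I+2\mu\,e(u)\big)=0,\qquad e(u)=\tfrac12(\nabla u+\nabla u^T).
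\]
Its Dirichlet problem is uniquely solvable. By the implicit function theorem, \eqref{nonlin} has a unique small solution when $f$ is small in $C^{2,\alpha}(\p\Omega)$, and this solution depends smoothly on $f$. For $f$ supported in $\Gamma$, the partial displacement-to-traction maps of the linear and the nonlinear problem are
\[
\Lambda^\Gamma_{\lambda,\mu}f=\big(\lambda(\dv u)I+2\mu\,e(u)\big)\nu\big|_\Gamma,
\qquad
\Lambda^\Gamma_W(f)=D_FW(x,I+\nabla u)\nu\big|_\Gamma .
\]
Here $u$ solves the respective problem and $\nu$ is the outward unit normal.

Our main result settles the partial data problem for the planar Lam\'e system with smooth coefficients.

\begin{thm}\label{thm1}
Let $\lambda_j,\mu_j\in C^\infty(\overline\Omega)$ satisfy $\mu_j>0$ and $\lambda_j+\mu_j>0$ on $\overline\Omega$, $j=1,2$. If $\Lambda^\Gamma_{\lambda_1,\mu_1}f=\Lambda^\Gamma_{\lambda_2,\mu_2}f$ for all $f\in C_c^\infty(\Gamma;\R^2)$, then $\lambda_1=\lambda_2$ and $\mu_1=\mu_2$ in $\Omega$.
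\end{thm}

\begin{thm}\label{thm2}
Let $W_1,W_2$ satisfy (i) and (ii), and suppose that $W_1-W_2$ vanishes to infinite order on $\Gamma\times\{I\}$. If $\Lambda^\Gamma_{W_1}(f)=\Lambda^\Gamma_{W_2}(f)$ for all small $f$ supported in $\Gamma$, then
\[
D_F^kW_1(x,I)=D_F^kW_2(x,I)\qquad\text{for all }x\in\Omega,\ k\ge0 .
\]
In particular, $W_1=W_2$ if both are real analytic in $F$.
\end{thm}

We write $z=x_1+ix_2$, $\p=\p_z$, $\db=\p_{\bar z}$, and identify a real vector field with $u=u^1+iu^2$. Set $d=\dv u$ and $\sigma=\p\bar u$. Then $2|\sigma|^2$ is the squared norm of the trace-free part of $e(u)$. A rotation invariant polynomial of degree $m+1$ in $e(u)$ has the form
\begin{equation}\label{iso}
\mathsf C(x,\nabla u)=\sum_{0\le 2k\le m+1}c_k(x)\,d^{\,m+1-2k}|\sigma|^{2k}.
\end{equation}
We use the same letter for the associated symmetric $(m+1)$-linear form. Both theorems follow from a completeness statement.

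\begin{prop}\label{main}
In both parts, the solutions are smooth on $\overline\Omega$ and their boundary values are supported in $\Gamma$.

\emph{(a) The case $m=1$.} Let $(\lambda_j,\mu_j)$ be as in Theorem \ref{thm1} and agree to infinite order on $\Gamma$. Suppose that
\[
\int_\Omega(\lambda_1-\lambda_2)\dv u_1\dv u_2+2(\mu_1-\mu_2)\,e(u_1):e(u_2)\,dx=0
\]
for all solutions of $L_1u_1=0$ and $L_2u_2=0$. Then $L_1=L_2$.

\emph{(b) The case $m\ge2$.} Let $\mathsf C$ be as in \eqref{iso}, with real $c_k\in C^\infty(\overline\Omega)$ vanishing to infinite order on $\Gamma$. Suppose that
\[
\int_\Omega \mathsf C(x,\nabla u_0,\dots,\nabla u_m)\,dx=0
\]
for all solutions of $Lu_l=0$, $l=0,\dots,m$. Then $\mathsf C=0$.
\end{prop}

\begin{proof}[Proof of the theorems from Proposition \ref{main}]
The displacement-to-traction map of the planar Lam\'e system is a pseudodifferential operator, and its full symbol on an open part of the boundary determines the Taylor series of $\lambda$ and $\mu$ there \cite{ANS,TL}. So in Theorem \ref{thm1} the parameters agree to infinite order on $\Gamma$. Green's formula gives the identity in (a), and the theorem follows.

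In Theorem \ref{thm2}, differentiation at $f=0$ and Theorem \ref{thm1} give $L_1=L_2=L$. Suppose that the Taylor series agree up to degree $m\ge2$, and let $\mathsf C$ be the term of degree $m+1$ of $W_1-W_2$. By (i) and the polar decomposition, $\mathsf C$ has the form \eqref{iso}.

Let $u^{(j)}$ solve the $j$th nonlinear problem with data $tf$, where $f\in C_c^\infty(\Gamma)$. The $t$-derivative of its total energy is $\int_\Gamma\Lambda^\Gamma_{W_j}(tf)\cdot f$, so the two total energies are equal. The difference $u^{(1)}-u^{(2)}$ is $O(t^m)$ and vanishes on $\p\Omega$. Since $u^{(2)}$ is a critical point of the $W_2$-energy, replacing it by $u^{(1)}$ changes that energy by $O(t^{2m})$. Hence
\[
0=\int_\Omega(W_1-W_2)(x,I+\nabla u^{(1)})+O(t^{2m})=t^{m+1}\int_\Omega\mathsf C(x,\nabla u)+O(t^{m+2}),
\]
where $Lu=0$ and $u|_{\p\Omega}=f$. Polarization and (b) give $\mathsf C=0$, and we conclude by induction on $m$.
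\end{proof}

Isotropy cannot be dropped from (b). If $\lambda,\mu$ are constant, then solutions satisfy $\db^2\sigma=0$, and $\re\big((\db^{m+2}X)\sigma^{m+1}\big)$ integrates to zero for every $X\in C_c^\infty(\Omega)$.

\subsection{Motivation and previous literature}

Theorem \ref{thm1} is the elastic counterpart of the Calder\'on problem with local data. The physical setting is a body that is clamped outside a small patch and tested on that patch alone.

With data on the whole boundary, Ikehata \cite{Ik} solved the linearized problem. Nakamura and Uhlmann \cite{NU93} treated planar parameters close to constants, and Imanuvilov and Yamamoto \cite{IY15} proved global uniqueness in the plane. In dimension three, uniqueness for $\mu$ close to a constant is due to Nakamura and Uhlmann \cite{NU94} and Eskin and Ralston \cite{ER}; see \cite{DD} for recent work on the general case.

With partial data, the planar scalar problem was solved in \cite{IUY10,GT} by reflecting CGO solutions at the inaccessible boundary. For the scalar anisotropic problem in dimensions $n\ge3$, uniqueness from one patch was announced in \cite{OAI}. For the Lam\'e system, the closest earlier results are those of Imanuvilov and Yamamoto \cite{IY11} in the plane and of Imanuvilov, Uhlmann and Yamamoto \cite{IUY12} in space. Both assume that $\mu$ is constant. To our knowledge, the planar problem with two variable parameters was open. Theorem \ref{thm1} contains the smooth cases of \cite{IY11} and of the Lam\'e theorem in \cite{IY15}.

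Third-order elastic constants have been recovered from time-dependent measurements in \cite{dHUW,UZ}. We know of no earlier static result like Theorem \ref{thm2}, even for $\Gamma=\p\Omega$. For quasilinear conductivities, higher-order linearization gave full data uniqueness in \cite{CFKKU,LW}, and Wu and Zhou \cite{WZ} treated partial data in the plane.

Our starting point is the method of \cite{WZ}, which builds on \cite{LW}; see also \cite{CLT}. One linearizes repeatedly, inserts CGO solutions whose individual phases have no critical points, and sorts the products according to the behaviour of the total phase. We use this idea in Sections 5 and 6. As in \cite{WZ}, the first nonlinear term needs a separate argument, which ends in a $\db$-equation.

We do not know how to make a reflected ansatz satisfy both components of the clamped boundary condition. Its place is taken by Proposition \ref{local}, whose main new ingredient is Lemma \ref{hartogs}. Several other ideas in its proof are borrowed. The passage from local to global by a tangent disc and an inversion is from \cite{DKSU}. The quantitative Runge approximation follows \cite{RS}. The $\db$-equation in the frequency goes back to \cite{BC}; see also \cite{BU}. The reduction of the Lam\'e system to one with principal part $\Delta$ is a variant of those in \cite{AITY,ER}. As we understand it, continuing a correspondence between solutions past the edge of the known region is also the strategy of \cite{OAI}.

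\section{CGO Solutions}

\subsection{A first-order form of the system}
Put $q=\frac12(\lambda+\mu)d$ and $\theta=q+\mu\p u$. Then
\begin{equation}\label{complex}
\tfrac14Lu=\db q+\p(\mu\db u)=\db\theta+(\p\mu)\bar\sigma-(\db\mu)\p u .
\end{equation}
Since $\theta=(\lambda+2\mu)\re\p u+i\mu\im\p u$, we have $\p u=a\theta+b\bar\theta$ with smooth real $a,b$.

\begin{lemma}\label{vekua}
For real $u$, the vector $\Z(u)=(u,\sigma,\theta,\p\theta)$ satisfies $\db\Z=A\Z+B\overline{\Z}+S$. Here $A,B$ are smooth matrices and $S$ is a real-linear combination of $Lu$ and $\nabla Lu$. In particular,
\begin{equation}\label{ineq}
|\db\Z(u)|\le C\big(|\Z(u)|+|Lu|+|\nabla Lu|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\db u=\bar\sigma$, and \eqref{complex} is the equation for $\db\theta$. Both $\p\db u=\db(a\theta+b\bar\theta)$ and $\p^2u=\p(a\theta+b\bar\theta)$ are therefore combinations of $\Z$, $Lu$ and their conjugates. The first of these is the conjugate of $\db\sigma$. Applying $\p$ to \eqref{complex} gives the equation for $\db\p\theta$.
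\end{proof}

We will often use the following inequality, for a vector valued $X\in C^1(\overline V)$ on a bounded open set $V\subset\C$:
\begin{equation}\label{maxp}
\sup_V|X|\le\sup_{\p V}|X|+4\operatorname{diam}(V)\sup_V|\db X| .
\end{equation}
It is the maximum principle for $X$ minus the Cauchy transform of $\db X$.

Let $Lu=0$, and apply \eqref{maxp} on a small annulus centred at $z_1$ to $\Z(u)(z-z_1)^{-j}$, $j\in\mathbb N$. The last term is absorbed, and optimizing in $j$ gives a three circles inequality. A chain of discs then gives unique continuation and the estimate
\begin{equation}\label{small}
\|u\|_{L^2(V_1)}\le C\|u\|_{L^2(V_0)}^\gamma\|u\|_{L^2(V)}^{1-\gamma}
\end{equation}
for solutions in a connected open set $V$. Here $V_0,V_1\Subset V$ are nonempty and open, and $\gamma\in(0,1)$ depends only on these sets and on $L$.

\subsection{Exact solutions}\label{exact}
Write $u=v+\mu^{-1}\nabla h$ with $h$ scalar. The terms containing $\nabla^2h\,\nabla\mu$ cancel in $Lu$, and we get
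\[
Lu=\mu\Delta v+\nabla\big[\Delta h+(\lambda+\mu)\dv u\big]-(\dv u)\nabla\mu+2e(v)\nabla\mu+M_0\nabla h
\]
with a smooth matrix $M_0$. The bracket vanishes exactly when
\[
\dv u=\mu(\lambda+2\mu)^{-1}(\dv v+\nabla\mu^{-1}\cdot\nabla h).
\]
Hence the pair of equations
\begin{equation}\label{pair}
Lu=0,\qquad\Delta h=-(\lambda+\mu)\dv u
\end{equation}
is equivalent to a system $(\p+V_2)(\db+V_1)Y=V_0Y$ for $Y=(v,h)\in\C^3$, with smooth matrices $V_j$.

Near a given point $x_0$, choose invertible matrices with $(\db+V_1)F_1=0$ and $(\p+V_2)F_2=0$. Put $Y=F_1\psi_1$ and $(\db+V_1)Y=F_2\psi_2$. Then \eqref{pair} is equivalent to
\begin{equation}\label{dirac}
\db\psi_1=B_1\psi_2,\qquad\p\psi_2=B_2\psi_1
\end{equation}
with smooth $3\times3$ matrices $B_j$. We write $\Psi=(\psi_1,\psi_2)$ and $u=\Pi\Psi$. The operator $\Pi$ has order one.

Let $0<\delta<R/4$, and place the origin so that $|x_0|=\delta$. Multiply $B_j$ by a cutoff $\beta_1(z/R)\beta_2(z/\delta)$ that equals one for $\delta/4\le|z|\le R$ and is supported in $\delta/8\le|z|\le2R$. In the variable $\xi=\delta/z$, the resulting system is
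\begin{equation}\label{dirac2}
\p_{\bar\xi}\psi_1=Q_1\psi_2,\qquad\p_\xi\psi_2=Q_2\psi_1,\qquad Q_j\in C_c^\infty(\C).
\end{equation}

\begin{lemma}\label{cgo}
Let $R$ be small, independently of $\delta$. Then \eqref{dirac2} has $6\times3$ matrix solutions $\Psi^\pm(\xi,\zeta)$, smooth in $(\xi,\zeta)\in\C^2$, such that
\begin{equation}\label{asym}
e^{-\zeta\xi}\Psi^+=\binom I0+O(\jz^{-1}),\qquad e^{-\bar\zeta\bar\xi}\Psi^-=\binom0I+O(\jz^{-1})
\end{equation}
locally uniformly with all $\xi$-derivatives, and
\begin{equation}\label{dbar}
\p_{\bar\zeta}\Psi^+=\Psi^-s^+(\zeta),\qquad\p_\zeta\Psi^-=\Psi^+s^-(\zeta).
\end{equation}
The matrices $s^\pm$ are $O(\jz^{-l})$ for every $l$, and $\|s^\pm\|_{L^2}\le CR$ with $C$ independent of $R$ and $\delta$.
\end{lemma}

\begin{proof}
Let $g_\zeta=e^{\zeta\xi}/(\pi\xi)$. We solve
\begin{equation}\label{integral}
\psi_1=\psi_1^0+g_\zeta*(Q_1\psi_2),\qquad\psi_2=\psi_2^0+\overline{g_\zeta}*(Q_2\psi_1),
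\end{equation}
where $(\psi_1^0,\psi_2^0)$ is $(e^{\zeta\xi}I,0)$ for $\Psi^+$ and $(0,e^{\bar\zeta\bar\xi}I)$ for $\Psi^-$. The two cases are symmetric, so we consider $\Psi^+$. The matrix $M=e^{-\zeta\xi}\psi_1$ has to satisfy
\[
M=I+S_0\big(Q_1S_\zeta(Q_2M)\big),
\]
where $S_0$ and $S_\zeta$ are convolutions with $1/(\pi\xi)$ and $e^{\bar\zeta\bar\xi-\zeta\xi}/(\pi\bar\xi)$. Both commute with derivatives, and both kernels have modulus $1/(\pi|\xi|)$.

These equations keep their form under the scaling $\xi'=R\xi/\delta=R/z$, $\zeta'=\delta\zeta/R$. In the scaled variable, the potentials and their derivatives up to order two are bounded by $CR\langle\xi'\rangle^{-2}$, uniformly in $\delta$. The convolution of $\langle\xi'\rangle^{-2}$ with $|\xi'|^{-1}$ is $O(\langle\xi'\rangle^{-1/2})$. So for small $R$ the Neumann series converges and \eqref{integral} is uniquely solvable. Moreover, $M-I$ and its derivatives up to order two are bounded by $CR\langle\xi'\rangle^{-1/2}$, uniformly in $\zeta$ and $\delta$.

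Now fix $\delta$. The operator $S_\zeta$ is bounded uniformly in $\zeta$ on H\"older functions supported in a fixed disc, and $S_0$ gains one derivative. Hence all derivatives of $M$ are locally bounded uniformly in $\zeta$. The identity $S_\zeta\phi=\zeta^{-1}(\phi-S_\zeta\p_\xi\phi)$ gives \eqref{asym}.

We have $\p_{\bar\zeta}g_\zeta=0$ and $\p_{\bar\zeta}\overline{g_\zeta}=e^{\bar\zeta\bar\xi}/\pi$. Differentiating \eqref{integral} and using uniqueness, we obtain \eqref{dbar} with
\[
s^+(\zeta)=\frac1\pi\int e^{\zeta\xi-\bar\zeta\bar\xi}Q_2M\,dA(\xi).
\]
Integration by parts shows that $s^+$ decreases rapidly. Its $L^2$ norm is invariant under the scaling, so we estimate it in the scaled variables, writing $M=I+(M-I)$. The first term contributes at most $CR$ by Plancherel's theorem. After two integrations by parts, the second is bounded by $CR\langle\zeta'\rangle^{-2}$.
\end{proof}

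\begin{lemma}\label{liouville}
Let $R$ be small and fix $\xi$. Let $w^\pm(\zeta)$ be smooth row vectors with $\p_{\bar\zeta}w^+=w^-s^+$, $\p_\zeta w^-=w^+s^-$ and $|w^\pm|\le C\jz^Ke^{\re\zeta\xi}$. Then there are unique row vectors $a_k,b_k$ such that, for both signs and all $\zeta$,
\[
w^\pm=\sum_{k=0}^K\big(a_k\,\p_\xi^k\psi_1^\pm+b_k\,\p_{\bar\xi}^k\psi_2^\pm\big).
\]
\end{lemma}

\begin{proof}
Put $F^+=e^{-\zeta\xi}w^+$ and $F^-=e^{-\bar\zeta\bar\xi}w^-$. Then $\p_{\bar\zeta}F^+$ and $\p_\zeta F^-$ decrease rapidly. Up to $O(\jz^{-1})$, the functions $F^+$ and $F^-$ are therefore polynomials of degree at most $K$, in $\zeta$ and in $\bar\zeta$ respectively.

The rows of $\p_\xi^k\psi_1^\pm$ satisfy the same equations as $w^\pm$. By \eqref{asym}, their polynomial parts are $(\zeta^kI+\text{lower terms},\,0)$. Those of $\p_{\bar\xi}^k\psi_2^\pm$ are $(0,\,\bar\zeta^kI+\text{lower terms})$. So there is exactly one combination whose subtraction removes both polynomial parts.

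After this subtraction, $F^\pm\in L^4$ are the Cauchy transforms of $\p_{\bar\zeta}F^+$ and $\p_\zeta F^-$. The Cauchy transform maps $L^{4/3}$ to $L^4$, so $\|F^\pm\|_{L^4}\le C\|s^\pm\|_{L^2}\|F^\mp\|_{L^4}$. Hence $F^\pm=0$ for small $R$.
\end{proof}

\subsection{Formal solutions}
We describe a complex vector field by the pair $u=u^1+iu^2$, $u^*=u^1-iu^2$. Thus $d=\p u+\db u^*$, $\sigma=\p u^*$, and $\bar\sigma$ is replaced by $\sigma^*=\db u$. The two components of $\frac14L$ are
\[
\LL u=\db q+\p(\mu\db u),\qquad\LL'u=\p q+\db(\mu\p u^*).
\]
A \emph{formal series} is an exponential times a sum $\sum_{l\le K}\tau^la_l(x)$ with smooth $a_l$. We call it $O(\tau^K)$, disregarding the exponential.

\begin{lemma}\label{formal}
Let $\N$ be a sufficiently small disc with a given centre, and let $\zeta\neq0$.

\emph{(a)} The Lam\'e system has formal solutions in $\N$ of the form
\[
u=e^{\tau\zeta z}\sum_{l\ge0}(\tau\zeta)^{-2-l}u_l,\qquad u^*=e^{\tau\zeta z}\sum_{l\ge0}(\tau\zeta)^{-1-l}u^*_l,
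\]
with coefficients independent of $\zeta$. They satisfy
\begin{equation}\label{orders}
\sigma=O(1),\qquad d=O(\tau^{-1}),\qquad\sigma^*=O(\tau^{-2}).
\end{equation}
At any one point of $\N$, the leading coefficients of $(\sigma,\tau\zeta d)$, or of $(\sigma,\tau\zeta\theta)$, can be prescribed arbitrarily.

\emph{(b)} Let $(w,w^*)$ be formal series in $\N$ with exponential $e^{\tau\zeta z}$, such that $\LL w=O(\tau^K)$ and $\LL'w=O(\tau^{K+1})$. If $w=O(\tau^{K-1})$ and $w^*=O(\tau^K)$ on a nonempty open subset, then the same holds on $\N$.
\end{lemma}

\begin{proof}
Let $q_l$ be the coefficient of $(\tau\zeta)^{-1-l}$ in $q$. The leading equations are
\begin{equation}\label{transport}
q_0=\tfrac12(\lambda+\mu)(u_0+\db u_0^*),\qquad q_0+\db(\mu u_0^*)=0,\qquad\db q_0+\mu\db u_0=0 .
\end{equation}
The first two give $\mu u_0=\kappa q_0+(\db\mu)u_0^*$, where $\kappa=(\lambda+3\mu)/(\lambda+\mu)>0$. The last two then become a complex-linear system $\db y=A_0y$ for $y=(u_0^*,q_0)$. On a small disc it has an invertible matrix solution. So $y$ can be prescribed at one point, and $y=0$ if it vanishes on an open set. The higher coefficients solve the same system with known right-hand sides. The leading coefficient of $\tau\zeta\theta$ is $(1+\kappa)q_0+(\db\mu)u_0^*$. This proves (a).

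For (b), suppose that $w=O(\tau^{K'-1})$ and $w^*=O(\tau^{K'})$ with $K'>K$. The corresponding coefficients of $\zeta w$ and $w^*$ solve \eqref{transport} and vanish on an open set. Hence they vanish, and $K'$ can be lowered by one.
\end{proof}

Complex conjugation gives formal solutions with exponential $e^{\tau\eta\bar z}$, $\eta\ne0$. For these, $\sigma$ and $\sigma^*$ exchange roles in \eqref{orders}.

\section{From partial data to pointwise identities}

Enlarge $\Omega$ to a smooth bounded domain $\Ot$ by pushing out a small arc that is compactly contained in $\Gamma$. Fix a disc $U_0\Subset\Ot\setminus\overline\Omega$. Extend the Lam\'e parameters smoothly, keeping the inequalities in (ii). In case (a) of Proposition \ref{main}, we take the two extensions equal outside $\Omega$. In case (b), we extend $\mathsf C$ by zero.

Let $G_j$ be the inverse of $L_j$ on $\Ot$ with zero Dirichlet condition. It is symmetric. For $f\in C_c^\infty(U_0)$, the restriction of $G_jf$ to $\Omega$ is a solution with boundary values supported in $\Gamma$.

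\begin{prop}\label{local}
Let $\U\subsetneq\Ot$ be a connected open set containing $\overline{U_0}$. There are a point $x_0\in\p\U\cap\Ot$, a disc $\N\subset\Ot\setminus\overline{U_0}$ centred at $x_0$, and an integer $K$ with the following property.

Let $P$ be any real differential operator of order two whose coefficients are smooth up to $\p\Ot$ and vanish on $\U$. Suppose that
\begin{equation}\label{orth}
\langle PG_1f,G_2g\rangle=0\qquad\text{for all }f,g\in C_c^\infty(U_0).
\end{equation}
Then, for $f\in C_c^\infty(U_0)$, the field $w=G_2PG_1f$ vanishes on $\U$. Its value at each $x\in\N$ depends only on the $K$-jet of $G_1f$ at $x$.
\end{prop}

The left side of \eqref{orth} equals both $\langle G_2PG_1f,g\rangle$ and $\langle f,G_1P^tG_2g\rangle$. The fields $G_2PG_1f$ and $G_1P^tG_2g$ solve homogeneous Lam\'e systems in $\U$. Using unique continuation once for each, we obtain
\begin{equation}\label{vanish}
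G_2PG_1f=0\quad\text{on }\U,\qquad f\in C_c^\infty(\U).
\end{equation}
Choose $x_0\in\p\U\cap\Ot$ on the boundary of a disc contained in $\U$. We may replace this disc by any smaller one that is internally tangent to it at $x_0$.

\subsection{Removing the boundary condition}

\begin{lemma}\label{runge}
For every small disc $D$ centred at $x_0$ there is a smaller concentric disc $D'$, independent of $P$, with the following property. If $u\in C^\infty(\overline D)$ and $L_1u$ has compact support in $\U\cap D$, then there is a unique smooth field $Tu$ on $D'$ with
\[
L_2Tu=Pu\quad\text{in }D',\qquad Tu=0\quad\text{on }\U\cap D'.
\]
Moreover, $\|Tu\|_{C^3(D')}\le C\|u\|_{C^l(D)}$ for some $l$.
\end{lemma}

\begin{proof}
Uniqueness follows from unique continuation. By \eqref{vanish} we may subtract $G_1L_1u$ from $u$, so we assume that $L_1u=0$ and $\|u\|_{H^2(D)}=1$.

Let $D_1\Subset D$ be a concentric disc. Let $f_n\in L^2(U_0)$ minimize $\|u-G_1f\|^2_{L^2(D_1)}+4^{-n}\|f\|^2$, and call the minimum $e_n^2$. Put $r=1_{D_1}(u-G_1f_n)$ and $v=G_1r$. The Euler--Lagrange equation says that $v=4^{-n}f_n$ on $U_0$, and it gives $e_n^2=\langle u,r\rangle$.

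Take $\chi\in C_c^\infty(D)$ equal to one near $\overline{D_1}$, and apply \eqref{small} to $v$ in $\Ot\setminus\overline{D_1}$. We find
\[
e_n^2=\langle L_1(\chi u),v\rangle\le C(4^{-n}\|f_n\|)^\gamma\|r\|^{1-\gamma}\le C2^{-\gamma n}e_n .
\]
Thus $\|u-G_1f_n\|_{L^2(D_1)}\le C2^{-\gamma n}$ and $\|f_n\|\le C2^n$.

Let $w_n=G_2PG_1(f_{n+1}-f_n)$. This field vanishes on $\U$. Since $P$ vanishes near $\overline{U_0}$, elliptic regularity gives $|\Z(w_n)|\le C2^n$, where $\Z$ is formed with $L_2$. On compact subsets of $D_1$ we also have $|L_2w_n|+|\nabla L_2w_n|\le C2^{-\gamma n}$.

Take a small disc $\{|z-z_1|<\rho\}\subset\U$ with $x_0$ on its boundary, whose closed double lies in $D_1$. Apply \eqref{ineq} and \eqref{maxp} to $\Z(w_n)\rho^{2n}(z-z_1)^{-2n}$ on $\rho<|z-z_1|<2\rho$. This gives
\[
|\Z(w_n)|\le C2^{-\gamma n}\big(|z-z_1|/\rho\big)^{2n}.
\]
Hence $G_2PG_1f_0+\sum_{n\geq0}w_n$ converges in $C^1$ on $|z-z_1|\le2^{\gamma/4}\rho$, which is a neighbourhood of $x_0$. Its limit is $Tu$. Interior regularity gives the estimate on a smaller disc.
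\end{proof}

\subsection{A maximum principle in position and frequency}
The next lemma improves a small exponential rate of growth to polynomial growth.

\begin{lemma}\label{hartogs}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $Z,Z'$ be smooth vector functions of $(\xi,\zeta)$, $\frac12\le|\xi|\le2$, $\zeta\in\C$, that vanish for $|\xi|\ge1$. Put $E=\max(|Z|,|Z'|)e^{-\re\zeta\xi}$. Suppose that, for some constants $A,b$,
\begin{align}
|\p_{\bar\xi}Z|,\ |\p_\xi Z'|&\le\big(\tfrac1{200}E+A\jz^4\big)e^{\re\zeta\xi},\label{h1}\\
|\p_{\bar\zeta}Z|,\ |\p_{\bar\zeta}Z'|&\le b\jz^{-3}E\,e^{\re\zeta\xi},\label{h2}\\
E&\le A\jz^4e^{\varepsilon_0|\zeta|}.\label{h3}
\end{align}
Then $E\le C\jz^K$ for $|\xi|\ge\frac34$, where $K$ depends only on $b$.
\end{lemma}

\begin{proof}
We prove the following claim, with an absolute constant $c>0$ and a constant $C_b\geq1$ that depends only on $b$.

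\emph{Let $\frac12\le r<1$ and $A'\ge A$, and suppose that $E\le A'\jz^4e^{\varepsilon|\zeta|}$ for $|\xi|\ge r$. If $j\geq0$ is an integer with $\varepsilon j\le c$, then}
\begin{equation}\label{claim}
E\le C_bA'\jz^4e^{t}\quad\text{for }|\xi|\ge r,\qquad t=3\varepsilon\big(r/|\xi|\big)^j|\zeta| .
\end{equation}

This is clear for $j=0$, and for $|\zeta|\le1$. Let $j\ge1$ and assume the claim for $j-1$. Since $E=0$ for $|\xi|\ge1$, this gives $E\le C\jz^4e^{2t}$.

Given a large $t_0$, choose a smooth function $\Theta$ with $\Theta(t)=t$ for $t\le t_0$, with $\Theta'=3$ for large $t$, and with $1\le\Theta'\le3$ and $t|\Theta''|\le10$ everywhere. Then
\[
M=\sup\big\{E\,|\zeta|^{-4}e^{-\Theta(t)}:\ |\xi|\ge r,\ |\zeta|\ge1\big\}
\]
is finite. Let $C_1$ be large, depending only on $b$. Let $\mathcal B$ be the set where $|\xi|\le r(1+1/j)$ or $|\zeta|\le C_1j$. In the first case $t\ge\varepsilon|\zeta|$, and in the second $\varepsilon|\zeta|\le cC_1$. So on $\mathcal B$ the expression in the supremum is at most $CA'$. Now fix $(\xi_0,\zeta_0)\notin\mathcal B$ with $r\le|\xi_0|<1$. We estimate $Z$ and $Z'$ there along two different curves.

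\emph{The estimate for $Z$.} The function $t$ is constant on the curve $\zeta=\zeta_0(\xi/\xi_0)^j$. The part of this curve that is outside $\mathcal B$ and has $|\xi|<1$ lies over an annulus. On this annulus consider
\[
X(\xi)=Z\,e^{-\zeta\xi}\zeta^{-4}e^{-\Theta(t)} .
\]
It vanishes on the outer circle and is at most $CA'$ on the inner circle. We have $|d\zeta/d\xi|\le2j|\zeta|$ and $|\zeta|\ge C_1j$. So \eqref{h1} and \eqref{h2} give $|\db X|\le M/100+4A$. By \eqref{maxp}, $|X(\xi_0)|\le M/2+CA'$.

\emph{The estimate for $Z'$.} Put $\varkappa=(j/|\zeta_0|)^{1/2}\le C_1^{-1/2}$ and consider the disc
\[
\xi=\xi_0+(\varkappa/j)\,\bar y,\qquad\zeta=\zeta_0-\varkappa|\zeta_0|\,y,\qquad y\in\C,\ |y|\le1 .
\]
It stays in the region $r\le|\xi|\le2$, $|\zeta|\ge1$. On it, $\re\zeta\xi$ is an affine function of $y$ minus $|y|^2$, and $\log|\zeta|$ is harmonic.

The first and second $y$-derivatives of $\log t$ are $O(\varkappa)$ and $O(\varkappa^2)$, and $t\le6\varepsilon|\zeta_0|$. Hence the second derivatives of $\Theta(t)$ are bounded by an absolute multiple of $\varepsilon|\zeta_0|\varkappa^2=\varepsilon j\le c$. For small $c$ we can therefore write
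\[
\re\zeta\xi+4\log|\zeta|+\Theta(t)=\re H(y)-|y|^2+\omega(y),
\]
where $H$ is holomorphic, $|\omega|\le\frac1{10}$ and $\omega(0)=0$.

The function $X(y)=Z'e^{-H(y)}$ is at most $e^{-9/10}M$ on $|y|=1$. Also
\[
\p_{\bar y}Z'=(\varkappa/j)\,\p_\xi Z'-\varkappa|\zeta_0|\,\p_{\bar\zeta}Z',
\]
so \eqref{h1} and \eqref{h2} give $|\db X|\le M/100+5A$ if $C_1$ is large. By \eqref{maxp},
\[
|X(0)|\le\big(e^{-9/10}+\tfrac8{100}\big)M+40A\le M/2+40A .
\]

The two estimates show that $M\le M/2+CA'$, where $C$ depends only on $b$. Letting $t_0\to\infty$ proves \eqref{claim}.

We now iterate the claim. Put $\varepsilon_n=2^{-n}\varepsilon_0$, $j_n=\lfloor c/\varepsilon_n\rfloor$, $r_0=\frac12$ and $r_{n+1}=6^{1/j_n}r_n$. Since $\sum1/j_n\le4\varepsilon_0/c$, all $r_n$ are less than $\frac34$ if $\varepsilon_0$ is small. By induction on $n$,
\[
E\le C_b^{\,n}A\jz^4e^{2^{-n}\varepsilon_0|\zeta|}\qquad\text{for }|\xi|\ge r_n .
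\]
It remains to choose $n$ with $\jz\le2^n<2\jz$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}
Apply Section \ref{exact} to $L_1$, and fix $R$ small enough for Lemmas \ref{cgo} and \ref{liouville}. Let $D$ be a disc of radius at most $R/2$ for which Lemma \ref{runge} holds, and let $2R'$ be the radius of $D'$.

Let $\delta\ll R'$. Place the origin so that $\{|z|<\delta\}\subset\U$ and $|x_0|=\delta$. Take $\chi$ equal to $0$ for $|z|\le\delta/3$ and to $1$ for $|z|\ge\delta/2$. Extend $T$ complex linearly and define, column by column,
\[
w^\pm(\cdot,\zeta)=T\big(\chi\,\Pi\Psi^\pm(\cdot,\zeta)\big).
\]
By the linearity and continuity of $T$, the fields $w^\pm$ satisfy \eqref{dbar}. They vanish for $|z|\le\delta$. Since $|\xi|\le3$ on the support of $\chi$, they obey $\|w^\pm\|_{C^3(D')}\le Ce^{4|\zeta|}$.

\emph{Step 1: polynomial growth.} Let $\mathbf w$ collect the columns of $w^+$ and $\overline{w^-}$. With $\Z$ formed with $L_2$, put
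\[
Z=\Z(\re\mathbf w)+i\Z(\im\mathbf w),\qquad Z'=\overline{\Z(\re\mathbf w)}+i\,\overline{\Z(\im\mathbf w)} .
\]
Here $\re\mathbf w$ and $\im\mathbf w$ are real vector fields, obtained componentwise. Replacing $\mathbf w$ by its conjugate turns $(Z,Z')$ into $(\overline{Z'},\overline Z)$. So \eqref{dbar} gives \eqref{h2}, with $b$ independent of $P$.

By \eqref{asym}, we have $|L_2\mathbf w|+|\nabla L_2\mathbf w|\le C\jz^4e^{\re\zeta\xi}$. The constant multiplying $|\Z|$ in \eqref{ineq} is independent of $\delta$, and $|dz/d\xi|\le4\delta$ for $|\xi|\ge\frac12$. So \eqref{h1} holds when $\delta$ is small.

To check \eqref{h3}, let $j=\lceil5|\zeta|/\log(R'/\delta)\rceil$ and consider
\[
X=\Z(\re\mathbf w)\,e^{-\zeta\xi}\xi^j\qquad\text{on }\delta\le|z|\le R' .
\]
It vanishes on the inner circle, is bounded uniformly in $\zeta$ on the outer one, and satisfies $|\db X|\le C|X|+C'\jz^4$. Since $R'$ is small, \eqref{maxp} gives $|X|\le C\jz^4$. The same holds for $\im\mathbf w$. Hence $E\le C\jz^42^j$ for $|\xi|\ge\frac12$. This implies \eqref{h3} once $5\log2\le\varepsilon_0\log(R'/\delta)$.

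Fix such a $\delta$; it does not depend on $P$. Let $\N$ be a small disc centred at $x_0$ and contained in $\{\delta/2<|z|<4\delta/3\}$. Lemma \ref{hartogs} gives $|w^\pm|\le C\jz^{K_0}e^{\re\zeta\xi}$ on $\N$, with $K_0$ independent of $P$.

\emph{Step 2: a differential operator.} By Lemma \ref{liouville},
\[
w^\pm=\mathcal D\Psi^\pm\quad\text{on }\N,\qquad\mathcal D\Psi=\sum_{k\le K_0}\big(a_k\,\p_\xi^k\psi_1+b_k\,\p_{\bar\xi}^k\psi_2\big).
\]
The uniqueness in that lemma says that, at each point and for every order $l$, the vectors $(\p_\xi^k\psi_1,\p_{\bar\xi}^k\psi_2)_{k\le l}$ of the columns of $\Psi^\pm(\cdot,\zeta)$ span the whole space as $\zeta$ varies. It follows that $a_k,b_k$ are smooth, and that they vanish for $|z|<\delta$.

By \eqref{dirac2}, these vectors determine the jets of any solution. So the identity $L_2\mathcal D\Psi=P\Pi\Psi$, which holds for $\Psi^\pm$, holds for every solution $\Psi$ of \eqref{dirac} in $\N$.

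Now let $u=G_1f$ with $f\in C_c^\infty(U_0)$. Solve the second equation of \eqref{pair} for $h$, and let $\Psi$ correspond to $(u,h)$. Then $\mathcal D\Psi$ and $G_2Pu$ solve the same equation in $\N$, and both vanish for $|z|<\delta$. Hence they are equal on $\N$.

Suppose that the $(K_0+1)$-jet of $u$ vanishes at $x$. The Taylor polynomial of $h$ at $x$ of degree $K_0+2$ is then harmonic, and we may subtract it from $h$. After this the $K_0$-jet of $\Psi$ vanishes at $x$, so $G_2Pu(x)=0$. This proves the proposition with $K=K_0+1$.\qed

\subsection{Passing to formal solutions}
For $l\geq 2$, let $J^l_x$ be the space of $l$-jets at $x$ of fields $u$ for which the $(l-2)$-jet of $L_1u$ vanishes at $x$. By ellipticity, these spaces form a smooth vector bundle.

\begin{lemma}\label{jets}
For $x\in\Ot\setminus\overline{U_0}$, every element of $J^l_x$ is the jet of $G_1f$ for some $f\in C_c^\infty(U_0)$.
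\end{lemma}

\begin{proof}
Let $\ell$ be a distribution of order at most $l$, supported at $x$, that annihilates all such fields. Then $G_1\ell$ vanishes on $U_0$, and by unique continuation it is supported at $x$. By ellipticity it has order at most $l-2$. Hence $\ell=L_1G_1\ell$ annihilates $J^l_x$.
\end{proof}

Locally, finitely many fields $G_1f$ give a frame of this bundle. So the conclusion of Proposition \ref{local} can be written as $w=\mathcal Du$ on $\N$, where $\mathcal D$ is now a smooth differential operator acting on $u=G_1f$.

Lemma \ref{jets} also shows that a multilinear differential identity that holds for the fields $G_1f$ holds for all local solutions and for all formal solutions. We shrink $\N$ so that Lemma \ref{formal} applies.

\section{Proof of Proposition \ref{main}: the case $m=1$}

Let $\U$ be the component containing $U_0$ of the interior of the set where $(\lambda_1,\mu_1)=(\lambda_2,\mu_2)$. Suppose that $\U\ne\Ot$. The hypothesis gives \eqref{orth} for $P=L_1-L_2$.

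By Proposition \ref{local}, there is a differential operator $\mathcal T=I+\mathcal D$ on $\N$ that maps solutions of $L_1$ to solutions of $L_2$. On $\U\cap\N$ it acts on solutions as the identity. By Lemma \ref{vekua}, on solutions of $L_1$ we can write
\[
\mathcal Tu=\gamma_0u+\gamma_1\bar u+\sum_{k\ge0}\big(\alpha_k\p^k\sigma+\beta_k\p^k\theta+\alpha_k'\db^k\bar\sigma+\beta'_k\db^k\bar\theta\big).
\]
The sum is finite and the coefficients are smooth.

Insert a formal solution from Lemma \ref{formal}(a), with $\zeta=1$. Part (b) of that lemma, applied to $L_2$, gives
\begin{equation}\label{Torder}
\mathcal Tu=O(\tau^{-2}),\qquad(\mathcal Tu)^*=O(\tau^{-1}).
\end{equation}
The terms $\p^k\sigma$ and $\p^{k+1}\theta$ have order $\tau^k$, and their leading coefficients at a point are independent. The terms $u$, $\theta$ and all the conjugated terms are $O(\tau^{-1})$. Working down from the highest $k$, the first relation in \eqref{Torder} gives $\alpha_k=\beta_{k+1}=0$ for all $k\ge0$. The second gives $\alpha'_k=\beta'_{k+1}=0$ in the same way. Thus
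\[
\mathcal Tu=\gamma_0u+\gamma_1\bar u+\beta_0\theta+\beta_0'\bar\theta .
\]

An infinitesimal rigid motion $u$ solves both Lam\'e systems. So $\mathcal Tu-u$ solves $L_2$ and vanishes on $\U\cap\N$, and therefore it vanishes on $\N$. Constants give $\gamma_0=1$ and $\gamma_1=0$. The rotation $u=iz$ has $\theta=i\mu_1$ and gives $\beta_0=\beta_0'$. Hence
\[
\mathcal Tu-u=\beta_0(\lambda_1+2\mu_1)\,d .
\]
On our formal solutions the left side is $O(\tau^{-2})$, while $d$ has an arbitrary coefficient at order $\tau^{-1}$. So $\beta_0=0$, and $\mathcal T$ is the identity on solutions.

It follows that $L_2$ annihilates $J^2_x$ for $x\in\N$. This means that $L_2u=nL_1u+n'\overline{L_1u}$ for some functions $n,n'$. The principal part of $L_ju$ is
\[
2(\lambda_j+3\mu_j)\,\p\db u+2(\lambda_j+\mu_j)\,\db^2\bar u .
\]
The term $\p^2u$ occurs only in $\overline{L_1u}$, so $n'=0$. Then $n=(\lambda_2+\mu_2)/(\lambda_1+\mu_1)$ is real and smooth.

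Both operators are formally symmetric, so $nL_1u=L_1(nu)$. Taking $u$ constant shows that $(n-1)u$ solves $L_1$. It vanishes on $\U\cap\N$, so $n=1$ on $\N$. The principal parts now show that the parameters agree on $\N$. Thus $x_0\in\U$, which is a contradiction. This proves (a).

\section{Proof of Proposition \ref{main}: the case $m=2$}

We begin with a reduction that is valid for every $m\ge2$. Now $L_1=L_2=L$ and $G_1=G_2=G$. Let $\U$ be the component containing $U_0$ of the interior of $\{\mathsf C=0\}$, and suppose that $\U\neq\Ot$. It is enough to prove that $\mathsf C=0$ on the disc $\N$ of Proposition \ref{local}.

For given $u_1,\dots,u_m$, define the multilinear expressions $p,g,g^*$ by
\[
\mathsf C(x,\nabla u_0,\nabla u_1,\dots,\nabla u_m)=p\,d(u_0)+g\,\sigma^*(u_0)+g^*\sigma(u_0).
\]
For $u_l=Gf_l$, $f_l\in C_c^\infty(U_0)$, let $w$ be the solution with zero Dirichlet data on $\p\Ot$ of
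\begin{equation}\label{source}
\LL w=\db p+\p g^*,\qquad\LL'w=\p p+\db g .
\end{equation}
Up to a constant factor, the right side is the divergence of the stress $\mathsf C(x,\cdot\,,\nabla u_1,\dots,\nabla u_m)$. With $u_2,\dots,u_m$ fixed, it is a second order operator acting on $u_1$. This operator satisfies \eqref{orth} by hypothesis.

The disc $\N$ and the order $K$ in Proposition \ref{local} do not depend on $P$, and $w$ is symmetric in $u_1,\dots,u_m$. Hence, on $\N$, the field $w$ is a smooth multilinear differential operator applied to $u_1,\dots,u_m$, and it vanishes on $\U\cap\N$.

By Lemma \ref{jets}, we may insert formal solutions with exponentials $e^{\tau\zeta_lz}$ or $e^{\tau\eta_l\bar z}$, and \eqref{source} still holds. The result is a formal series $w$ whose exponential carries the total phase. Its coefficients are Laurent polynomials in the individual frequencies. Therefore \emph{an order bound for $w$ that holds for generic frequencies also holds when a sum of frequencies is zero}, as long as each frequency is nonzero.

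Now let $m=2$, so that $\mathsf C=c_0d^3+c_1d\sigma\sigma^*$. Take the phases $\tau\zeta_1z$ and $\tau\zeta_2z$, and put $\zeta=\zeta_1+\zeta_2$. With subscripts referring to the two solutions, \eqref{orders} gives
\begin{align*}
g&=\tfrac16c_1(d_1\sigma_2+\sigma_1d_2)=O(\tau^{-1}),\\
p&=c_0d_1d_2+\tfrac16c_1(\sigma_1\sigma_2^*+\sigma_1^*\sigma_2)=O(\tau^{-2}),\\
g^*&=\tfrac16c_1(d_1\sigma^*_2+\sigma^*_1d_2)=O(\tau^{-3}).
\end{align*}
So $\LL w=O(\tau^{-2})$ and $\LL'w=O(\tau^{-1})$. When $\zeta\neq0$, Lemma \ref{formal}(b) gives
\begin{equation}\label{worder}
w=O(\tau^{-3}),\qquad w^*=O(\tau^{-2}).
\end{equation}
By continuity, \eqref{worder} also holds for $\zeta_1=1$, $\zeta_2=-1$.

For this choice the exponential disappears, and derivatives no longer raise the order. Let $g_{-1}$ be the coefficient of $\tau^{-1}$ in $g$. The second equation of \eqref{source} gives $\db g_{-1}=0$. Since $g_{-1}$ vanishes on $\U\cap\N$, it vanishes on $\N$. At any given point we can prescribe the leading coefficients of $\sigma_l$ and $d_l$ to be $1$. Hence $c_1=0$ on $\N$.

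Now $g=g^*=0$. Let $y$ and $p_{-2}$ be the coefficients of $\tau^{-2}$ in $w^*$ and $p$, and put $q_{-2}=\frac12(\lambda+\mu)\db y$. At order $\tau^{-2}$, the equations \eqref{source} read
\[
\db q_{-2}=\db p_{-2},\qquad\p q_{-2}+\db(\mu\p y)=\p p_{-2}.
\]
All these functions vanish on $\U\cap\N$. The first equation gives $q_{-2}=p_{-2}$. The second then gives $\p y=0$, and so $y=0$. Hence $p_{-2}=0$, which means that $c_0=0$ on $\N$.

\section{Proof of Proposition \ref{main}: the case $m\ge3$}

We keep the notation of Section 5. Suppose that $\mathsf C$ does not vanish on $\N$. Let $k$ be the largest index with $c_k\not\equiv0$ on $\N$, and fix $x\in\N$ with $c_k(x)\ne0$. Put $a=\max(k,2)$. Since $m\ge3$ and $2k\le m+1$, we have $a\le m-1$. We choose the phases
\[
\tau\zeta_1z,\ \dots,\ \tau\zeta_az,\qquad\tau\eta_{a+1}\bar z,\ \dots,\ \tau\eta_m\bar z ,
\]
and write $\zeta=\sum\zeta_l$ and $\eta=\sum\eta_l$.

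Fix a \emph{base point} at which all the frequencies are nonzero, $\zeta=0$ and $\eta\neq0$. This is possible because $a\ge2$. At the base point, normalize the leading coefficients at $x$ to be $1$: those of $\sigma$ and $d$ for the holomorphic phases, and those of $\sigma^*$ and $d$ for the antiholomorphic ones.

\subsection{The leading equations}
Suppose that $p,g,g^*=O(\tau^l)$. For $\zeta\eta\neq0$ the symbol of $L$ at the total phase is invertible, so $w,w^*=O(\tau^{l-1})$. By continuity, this also holds at the base point.

Use hats for the coefficients at $x$ of these orders, and put $\hat q=\frac12(\lambda+\mu)(\zeta\hat w+\eta\hat w^*)$. The top order terms of \eqref{source} are
\begin{equation}\label{top}
\eta\hat q+\mu\zeta\eta\hat w=\eta\hat p+\zeta\hat g^*,\qquad
\zeta\hat q+\mu\zeta\eta\hat w^*=\zeta\hat p+\eta\hat g .
\end{equation}
They have two consequences.
\begin{itemize}
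\item[(A)] At the base point, $\hat g=0$. This is the second equation with $\zeta=0$.
\item[(B)] If $\hat g$ and $\hat g^*$ vanish for all frequencies, then $\hat p=0$ at the base point. Indeed, for $\zeta\eta\neq0$ the equations give $\zeta\hat w=\eta\hat w^*$, and then $\hat p=(\lambda+2\mu)\zeta\hat w$. Now let $\zeta\to0$.
\end{itemize}

\subsection{Counting the orders}
The polarization of $d^{\,m+1-2k'}(\sigma\sigma^*)^{k'}$ is a sum, with positive weights, over all ways of distributing these factors among $u_0,\dots,u_m$. We apply \eqref{orders} to $u_1,\dots,u_m$. Each factor $d$ contributes $\tau^{-1}$. A factor $\sigma$ on a holomorphic phase, or $\sigma^*$ on an antiholomorphic phase, contributes $\tau^0$. The opposite placements contribute $\tau^{-2}$. So the term with index $k'$ contributes $O(\tau^{2k'-m})$ to $p$ and $O(\tau^{2k'-m-1})$ to $g$ and $g^*$.

Suppose that $2k=m+1$. Then $p,g,g^*=O(1)$. There are $a=k$ holomorphic phases and $k-1$ antiholomorphic ones. The coefficient of $\tau^0$ in $g$ comes from placing the $k$ factors $\sigma$ on the former and $k-1$ factors $\sigma^*$ on the latter. At the base point it is a positive multiple of $c_k(x)$. This contradicts (A).

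Suppose that $2k\le m$. Then $p=O(\tau^{2k-m})$, while $g$ and $g^*$ have lower order. We have $k\le a$ and $k\le m-a$. So all factors $\sigma$ can be placed on holomorphic phases and all factors $\sigma^*$ on antiholomorphic ones. At the base point, the coefficient of $\tau^{2k-m}$ in $p$ is therefore a positive multiple of $c_k(x)$. This contradicts (B).

Hence $\mathsf C=0$ on $\N$. As in Section 4, this gives $x_0\in\U$, which is impossible. So $\U=\Ot$, and the proof of Proposition \ref{main} is complete.\qed

\end{document}
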